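# The critical point of the loop O(2) model is 1/√2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the loop O(2) model on the hexagonal lattice has exponential decay of loop sizes for every edge weight $x<1/\sqrt2$. Together with the known delocalisation for $1/\sqrt2\le x\le1$, this proves the conjecture of Fan, Domany and Nienhuis on the location of the transition. Equivalently, it identifies the roughening point of integer-valued Lipschitz functions on the triangular lattice. By a different argument, we also prove exponential decay for all $n>2$ and $x\le1/\sqrt n$.

## 1. Introduction

Let $\mathbb T=\mathbb Z+e^{i\pi/3}\mathbb Z$ and let $\mathbb H$ be the dual hexagonal lattice. We call the vertices of $\mathbb T$ *faces*. A loop configuration is a subgraph of $\mathbb H$ with all degrees even. Given a finite edge set $\Omega$ and a loop configuration $\xi$, the loop O($n$) measure $\mathbb P_\Omega^\xi$ is supported on configurations equal to $\xi$ outside $\Omega$, with weights
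$$x^{\#\text{edges in }\Omega}\;n^{\#\text{loops meeting }\Omega}.$$

Nienhuis [N] predicted that, for $0\le n\le2$, the model passes from exponential decay to macroscopic loops at
$$x_c(n)=\big(2+\sqrt{2-n}\big)^{-1/2}.$$
The value $x_c(2)=1/\sqrt2$ goes back to [F, DMNS]. For $n>2$, exponential decay is expected for all $x$.

**Previous results.** The transition point was known for $n=1$ (the Ising model) and for $n=0$ (Duminil-Copin and Smirnov [DS]).

Duminil-Copin [DC] used parafermionic observables to bound a boundary sum of connection probabilities from below. This excludes exponential decay for critical FK percolation with $1\le q\le 4$. Duminil-Copin, Glazman, Peled and Spinka [DGPS] used such observables to obtain macroscopic loops at $x_c(n)$ for $n\in[1,2]$.

For $n=2$, macroscopic loops were obtained by Glazman and Manolescu [GM1] at $x=1$, and by Glazman and Lammers [GL] for all $x\in[1/\sqrt2,1]$. In that range of $x$, see also [GHZ] for $n\in[1,2]$, and the preprint [O1] for a Gaussian free field limit.

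Exponential decay was known for large $n$ [DPSS], for $x\le x_c(0)+\varepsilon(n)$ [T], and for $n>1$, $x<1/\sqrt3+\varepsilon(n)$ [GM2]. At $n=2$, the remaining interval below $1/\sqrt2$ is stated as open in [GL, GHZ]. A basic obstacle is that no monotonicity in $x$ is known.

**New results.** For $n\ge1$ and $nx^2\le1$ there is a unique periodic Gibbs measure $\mathbb P$ [DGPS]. Let $\mathsf D$ be the supremum of the diameters of the loops surrounding the origin.

**Theorem 1.** *Let $n=2$ and $0<x<1/\sqrt2$. There is $c>0$ such that $\mathbb P(\mathsf D\ge k)\le e^{-ck}$ for all $k\ge1$.*

**Theorem 2.** *The same holds for all real $n>2$ and $0<x\le1/\sqrt n$.*

Thus $(2,1/\sqrt2)$ is the only point of the region $\{n\ge2,\ nx^2\le1\}$ with macroscopic loops. We do not treat $n<2$, or $n>2$ with $x>1/\sqrt n$.

Let $G\subset\mathbb T$ be finite with connected complement. A random Lipschitz function on $G$ is a function $h:\mathbb T\to\mathbb Z$ that vanishes outside $G$ and has increments in $\{-1,0,1\}$, sampled with a weight $x$ for each nonzero increment.

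**Corollary 3.** *For $0<x\le1$, the variance of $h(0)$ is bounded uniformly in $G$ if and only if $x<1/\sqrt2$.*

**Method.** For $n=2$ we use a positively associated percolation with red, blue and grey sites, in which grey sites have weight $1-2x^2$. As in [DC], the central quantity is a boundary sum of connection probabilities. We bound it from below by exchanging the colour of a path. Unlike the parafermionic identity, this works away from the critical point.

We then open the grey sites in two stages. If macroscopic loops exist, the first stage increases the boundary sum at scale $m$ to at least $c\log m$. The second stage then pushes a crossing probability above one.

The representation is the counterpart, for $x\le1/\sqrt2$, of the site percolation in [GL], which is credited there to Harel and Spinka. See [L] for its six-vertex analogue. We count pivotal sites by conditioning on a cluster, as in [DT].

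For $n>2$ we orient the loops with a bias, as in [BKW, RS]. The resulting height function drifts logarithmically near a flat wall, whereas reflection positivity forces its mean to be harmonic. Related uses of reflection positivity appear in [DKLM] and, with a spectral sum rule on $\mathbb T$, in [O2].

## 2. The dichotomy

Let $\Lambda_k$ be the ball of radius $k$ in $\mathbb T$. Let $A_k$ be the annulus of edges of $\mathbb H$ associated with $\Lambda_{2k}\setminus\Lambda_k$. We use the following results.

**Theorem A** ([DGPS, Theorems 2, 4, 5, 6 and Proposition 3]). *Let $n\ge1$ and $nx^2\le1$.*

1. *The measure $\mathbb P$ is invariant under the automorphisms of $\mathbb H$ and has no infinite paths. Either the conclusion of Theorem 1 holds, or there is $c>0$ such that*
$$\mathbb P^\xi_{A_k}(\text{some loop in }A_k\text{ surrounds }0)\ge c\quad\text{for all }k>1\text{ and all }\xi.\tag{A2}$$
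2. *The loops are the interfaces of spin measures $\mu_G^\tau$ on $\{\pm\}^{\mathbb T}$. These satisfy the FKG inequality and increase with the boundary condition $\tau$. The limits $\mu^\pm$ exist and are extremal, and their interfaces have law $\mathbb P$. Infinite plus and minus clusters do not coexist under $\mu^\pm$.*
3. *Under (A2), $\mu^+=\mu^-$. Moreover, rectangles of fixed shape are crossed by either sign with probability bounded below, for arbitrary boundary conditions at a proportional distance.*

We prove Theorems 1 and 2 by showing that (A2) is contradictory. Constants $c,C,a>0$ may depend on $n$ and $x$, and may change from line to line.

*Proof of Corollary 3 from Theorem 1.* The variance is unbounded for $x\in[1/\sqrt2,1]$ by [GL]. Let $x<1/\sqrt2$.

Under $\mu^-$ there is no infinite plus cluster. Otherwise, spin-flip symmetry and $\mu^-\le\mu^+$ would give coexistence. A finite plus cluster is surrounded by a loop. By Theorem 1, the diameter of the plus cluster of a given face therefore has an exponential tail under $\mu^-$, and hence under $\mu_G^-\le\mu^-$.

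Every loop has a plus path along one side. By a union bound, the largest diameter of a loop around $0$ has an exponential tail, uniformly in $G$. Finally, $\operatorname{Var}h(0)$ is the expected number of loops around $0$, since the level lines of $h$ form the loop O(2) model and have independent symmetric signs. ∎

## 3. A three-colour percolation

In Sections 3–6 we take $n=2$, set $\varepsilon=1-2x^2>0$, and assume (A2).

Call the vertices of one bipartite class of $\mathbb H$ *sites*, and the other vertices *junctions*. Two sites are adjacent if they share a junction. The sites then form a triangular lattice, with graph distance $|\cdot-\cdot|$ and balls $B(z,r)$. We write $B_r$ for the ball about a fixed site next to the origin. When measuring distances, we identify each junction with its neighbouring site in a fixed direction.

For a set $U$ of sites, let $E(U)$ be the set of edges of $\mathbb H$ incident to $U$. Let $\partial U$ be the set of junctions adjacent to both $U$ and $U^c$. A junction of $\partial U$ has degree at most two in $E(U)$.

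### The measure

Let $U$ be finite. A *boundary condition* is a pair $\xi=(\xi_0,\xi_1)$ of arbitrary partitions of $\partial U$, called the red and blue wirings. For $\omega\in[0,1]^U$, a site $t$ is *red* if $\omega_t=0$, *blue* if $\omega_t=1$, and *grey* otherwise.

Let $N_i(\omega)$ be the number of subsets of $E(\{\omega=i\})$ that have all degrees even once each class of $\xi_i$ is identified to a point. Define
$$\phi_U^\xi(d\omega)\propto N_0(\omega)N_1(\omega)\prod_{t\in U}\lambda(d\omega_t),\qquad \lambda=x^2\delta_0+x^2\delta_1+\varepsilon\,\mathrm{Leb}_{(0,1)}.$$

A boundary condition increases when blue wirings are added or red wirings are removed. The smallest one is denoted by $0$. It has one red class $\partial U$ and no blue wiring.

We record five properties.

**Monotonicity.** The measure $\phi_U^\xi$ satisfies FKG and increases with $\xi$. Indeed, $\log_2N_i$ is the dimension of a cycle space, which is a supermodular function of the edge set. Each edge has exactly one site as an endpoint, so $N_0N_1$ satisfies the FKG lattice condition. Regarding wirings as extra edges gives the comparison of boundary conditions.

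**Markov property.** For $V\subset U$, the law on $V$ given $\omega|_{U\setminus V}$ is $\phi_V^{\xi'}$, where $\xi'$ consists of the induced wirings. In particular it dominates $\phi^0_V$. On either side of a red circuit, the junctions along the circuit are wired together in red and have no blue wiring. The same holds with the colours exchanged.

**Symmetry and finite energy.** The map $\omega\mapsto1-\omega$ exchanges red and blue. Given all other sites, $\omega_t$ has law proportional to $b_0x^2\delta_0+b_1x^2\delta_1+\varepsilon\,\mathrm{Leb}$, with $b_0,b_1\in\{1,2,4\}$.

**Loops.** Given $\omega$, choose uniformly a red subgraph $\alpha$ counted by $N_0$ and a blue subgraph $\beta$ counted by $N_1$. Each used site carries two edges, and $\lambda$ has total mass one. Integrating out $\omega$ therefore gives the weight
$$x^{|\alpha|+|\beta|}\,\mathbf 1\{\alpha\cap\beta=\emptyset\}.\tag{1}$$
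With no wirings, this is the loop O(2) model with independently coloured loops.

**Sprinkling.** For $s\in(0,1]$, call $t$ *$s$-open* if $\omega_t\ge s$. Write $\leftrightarrow_s$ for connection by a path of $s$-open sites of $U$. A path starts at a junction if its first site is adjacent to that junction, and similarly for its end. We write $\leftrightarrow$ for $\leftrightarrow_1$, that is, for blue connection.

Given the colours, the grey values are independent and uniform. Let $\mathcal A_s$ be a fixed increasing event applied to the set of $s$-open sites. Russo's formula and finite energy give
$$-\frac{d}{ds}\phi_U^\xi(\mathcal A_s)=\sum_t\phi_U^\xi(t\text{ grey and pivotal})\ge\frac\varepsilon4\sum_t\phi_U^\xi(t\text{ pivotal}).\tag{2}$$
The strict inequality $\varepsilon>0$ is used only through (2).

### Crossing estimates

Take a very large ball with no wirings. By (A2) and (1), with probability at least $c$ there are a blue loop in $A_k$ and a red loop in $A_{8k}$, both surrounding the origin. Their sites form a blue circuit and a red circuit.

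Condition on the outermost red circuit in $B_{20k}\setminus B_{4k}$. The law in its interior $V$ is $\phi^0_V$, which is dominated by $\phi^0_{B_{20k}}$. Hence, for large $k$, a blue circuit in $A_k$ has probability at least $c$ under $\phi^0_{B_{20k}}$. The same then holds under every $\phi^\xi_U$ with $U\supset B_{20k}$.

Chaining translates of this event by FKG gives the usual box-crossing property:

**(RSW)** *Under any $\phi_U^\xi$, a large annulus or rectangle of fixed shape, at a proportional distance from $U^c$, contains a blue circuit or crossing with probability at least $c$. The same holds for red.*

Red circuits in successive annuli block blue paths. Since $\phi_U^0$ is dominated by the measure in any ball containing $U$, we obtain, for all $U$, $y$ and $1\le r\le R$,
$$\phi_U^0\big(\text{a blue path crosses }B(y,R)\setminus B(y,r)\big)\le C(r/R)^a.\tag{3}$$

Below, $r_0$ denotes a sufficiently large constant.

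## 4. Colour exchange and boundary sums

For a partition $\partial U=X\sqcup Y$, let $\phi_U^{X,Y}$ be the measure in which $X$ is one red class, $Y$ is one blue class, and there are no other wirings. Set
$$Q_U(X,Y)=\sum_{v\in X}\phi_U^{X,Y}(v\leftrightarrow Y).$$

**Lemma 4 (colour exchange).**

(i) *$Q_U(X,Y)\le C\,Q_U(Y,X)$.*

(ii) *Let $v\ne w$ belong to $\partial U$. Under $\phi_U^0$, the probability that a component of $\alpha$ is a path with ends $v$ and $w$ is at most $\phi_U^0(v\leftrightarrow w)$.*

*Proof.* (i) Let $Z$ be the total weight (1) of the pairs in which $\alpha$ is even outside $X$ and $\beta$ is even outside $Y$.

Fix $v\in X$. Given $\omega$, count the blue subgraphs that are odd at $v$ and even elsewhere outside $Y$. Taking the symmetric difference with a fixed path from $v$ to $Y$ shows that their number is $N_1(\omega)\mathbf 1\{v\leftrightarrow Y\}$.

By FKG and finite energy, it costs only a constant factor to require also that all neighbours of $v$ in $U$ are blue. So the pairs $(\alpha,\beta)$ in which $\beta$ is such a subgraph and $\alpha$ avoids $v$ have total weight at least $cZ\phi_U^{X,Y}(v\leftrightarrow Y)$.

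In such a pair, $\beta$ has maximal degree at most two. Its component at $v$ is therefore a path $\gamma$ ending at some $w\in Y$. The subgraph $\alpha$ avoids every vertex of $\gamma$. At $v$ this holds by assumption. At any other vertex of $\gamma$ in $X$, no edge is left. At a vertex outside $X$, at most one edge is left and $\alpha$ is even.

Move $\gamma$ from $\beta$ to $\alpha$. This preserves the weight. The new blue subgraph is even outside $Y$, and the new red subgraph has $w$ as its only odd vertex outside $X$. We recover $\gamma$ as the red component of $w$, and $v$ as its other end. So the map is injective on triples $(v,\alpha,\beta)$.

By the same counting as above, all pairs of the new type have total weight
$$Z\sum_{w\in Y}\phi_U^{X,Y}(w\text{ is joined to }X\text{ in red})=Z\,Q_U(Y,X).$$

(ii) Move the path from $\alpha$ to $\beta$. This is a weight-preserving injection into the pairs in which $\beta$ is odd exactly at $v$ and $w$. Their total weight, divided by the partition function, is $\phi_U^0(v\leftrightarrow w)$. ∎

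Let $I$ and $O$ be the inner and outer boundaries of the annulus $A=B_{4r}\setminus B_r$, and define
$$\Psi(r)=Q_A(I,O).$$
The next two lemmas show that $\Psi$ controls sums over arbitrarily rough boundaries.

**Lemma 5 (upper bound).** *Let $U$ be finite, let $r\ge r_0$, and let $\mathcal E$ be an event determined outside $B(y,4r)$. Then*
$$\sum_{v\in\partial U\cap B(y,r/2)}\phi_U^0\big(v\leftrightarrow B(y,4r)^c,\ \mathcal E\big)\le C\,\Psi(r)\,\phi_U^0(\mathcal E).$$

*Proof.* Centre all balls at $y$. Put
$$F=B_r\setminus U,\qquad V=B_{4r}\setminus F,\qquad W=U\cap B_{4r}.$$
Then $\partial V=X\sqcup O$, where $X$ consists of junctions adjacent to $F$. Every $v$ in the sum belongs to $X$.

Condition $\phi_U^0$ on the configuration outside $B_{4r}$. In the induced boundary condition on $W$, all of $\partial U\cap\partial W$ is wired in red, and blue wirings occur only within $O$.

Compare this with $\phi_V^{X,O}$ conditioned on $V\setminus W$ being red. There, red wirings occur only within $\partial U\cap\partial W$, and all of $O\cap\partial W$ is wired in blue. This second boundary condition is larger. Removing the conditioning on $V\setminus W$ increases the measure further. Hence the conditional sum is at most $Q_V(X,O)$, which is at most $CQ_V(O,X)$ by Lemma 4.

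A blue path from $O$ to $X$ contains a path in $A$ from $O$ to $I$. Also, the restriction of $\phi_V^{O,X}$ to $A$ is dominated by $\phi_A^{O,I}$. Using Lemma 4 again,
$$Q_V(O,X)\le Q_A(O,I)\le C\Psi(r).\qquad∎$$

Write $d_U(z)=\operatorname{dist}(z,U^c)$. Call a finite set $U$ *admissible* if every component of $U^c$ has diameter at least $\frac1{10}\max d_U$.

**Lemma 6 (lower bound).** *Let $U$ be admissible, let $r\ge r_0$, and suppose $10r\le d_U(z)\le40r$. Then*
$$\sum_{v\in\partial U}\phi_U^0\big(v\leftrightarrow B(z,2r)\big)\ge c\,\Psi(r).$$

*Proof.* Centre all balls at $z$ and put $U'=U\setminus B_r$. By (RSW), there is a blue circuit in $B_{2r}\setminus B_r$ with probability at least $c$. Given the innermost one, the law outside it dominates the restriction of $\phi_{U'}^{\partial U,I}$. The sum in the statement is therefore at least
$$cQ_{U'}(\partial U,I)\ge c\,Q_{U'}(I,\partial U)=c\sum_{w\in I}\phi_{U'}^{\partial U,I}(w\text{ is joined to }\partial U\text{ in red}),$$
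where we used Lemma 4.

Let $\Lambda$ be a ball much larger than $U$. By monotonicity, each term is at least the probability, under $\phi_{\Lambda\setminus B_r}^{\partial\Lambda,I}$, that a red path joins $w$ to a site of $U^c$.

Under this measure, with probability at least $c$ there is a red circuit in $B_{4r}\setminus B_{2r}$ joined in red to $U^c$. This follows from (RSW), because $U^c$ contains a connected set of diameter of order $r$ at distance of order $r$ from $z$.

Condition on the outermost red circuit $\Gamma$ in this annulus and on its exterior. The preceding event is then determined. The law between $B_r$ and $\Gamma$ is dominated by the restriction of $\phi_A^{O,I}$. Hence $w$ is joined to $\Gamma$ in red with conditional probability at least $\phi_A^{O,I}(w\text{ is joined to }O\text{ in red})$. By colour symmetry, these probabilities sum to $\Psi(r)$. ∎

**Lemma 7.** *$\Psi(r)\ge c$ for all $r\ge r_0$.*

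*Proof.* Let $U=B_{20r}\setminus B_r$, with inner boundary $X$ and outer boundary $Y$. Work under $\phi_U^0$, in which $X\cup Y$ is a single red class. By monotonicity and (RSW), with probability at least $c$ there is a path $\pi\subset E(\{\omega=0\})$ from $X$ to $Y$.

Given such an $\omega$, the map $\alpha\mapsto\alpha\triangle\pi$ preserves the law of $\alpha$. It changes the parity of the number of odd vertices of $\alpha$ in $X$. When that number is odd, some component of $\alpha$ is a path with one end in $X$ and the other in $Y$. Lemma 4(ii) gives
$$\sum_{v\in X,\,w\in Y}\phi_U^0(v\leftrightarrow w)\ge c.$$

Cover $X$ and $Y$ by boundedly many balls of radius $r/2$ centred on them. For a ball on $X$ and a ball on $Y$, the concentric balls of radius $4r+1$ are disjoint. Two applications of Lemma 5 bound the last sum by $C\Psi(r)^2$. ∎

## 5. Boundary sums cannot be large

An *$m$-domain* is a set $U$ with $B_{10m}\subset U\subset B_{30m}$ and $U^c$ connected. Put $K=B_{2m}$ and
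$$\Phi_s(U)=\sum_{v\in\partial U}\phi_U^0(v\leftrightarrow_sK).$$
This is nonincreasing in $s$.

**Proposition 8.** *For every $m\ge r_0$ there is an $m$-domain $U$ with $\Phi_{1/2}(U)\le C$.*

*Proof.* Work under $\phi=\phi^0_{B_{30m}}$. Let $S=B_{30m}\setminus B_{30m-1}$, and fix $s\in(0,1/2]$. Let $\mathcal C$ be the set of sites joined to $S$ by an $s$-open path. Let $U$ be obtained from $B_{30m}$ by removing $S$, $\mathcal C$ and the neighbours of $\mathcal C$.

The set $U^c$ is connected. With probability at least $c$ there is a red circuit in $B_{20m}\setminus B_{10m}$, and then $U$ is an $m$-domain. The event $\{U=U_0\}$ is determined outside $U_0$. So, given $U$, the law inside $U$ dominates $\phi_U^0$.

Suppose that $U$ is an $m$-domain and that $v\in\partial U$ satisfies $v\leftrightarrow_sK$ within $U$. Any site outside $U$ adjacent to $v$ is then closed and pivotal for $\{K\leftrightarrow_sS\}$. Each site is adjacent to three junctions, so (2) gives
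$$-\frac d{ds}\phi(K\leftrightarrow_sS)\ge c\varepsilon\min_U\Phi_s(U)\ge c\varepsilon\min_U\Phi_{1/2}(U),$$
where the minima are over $m$-domains. The integral of the left side over $(0,1/2]$ is at most one. ∎

Lemma 6 gives $\Phi_{1/2}(U)\ge\Phi_1(U)\ge c\Psi(m)$. Combining this with Lemma 7 and Proposition 8, we find that for all $m\ge r_0$,
$$c\le\Psi(m)\le C,\qquad\text{and}\qquad\Phi_1(U)\ge c\ \text{ for every $m$-domain }U.\tag{4}$$

## 6. Boundary sums must be large

**Proposition 9.** *For all large $m$, every $m$-domain $U$ satisfies $\Phi_{1/2}(U)\ge c\log m$.*

This contradicts Proposition 8, and so proves Theorem 1.

The proof uses a substitute for harmonic measure. For an admissible set $V$ and $z\in V$, put $d=d_V(z)$ and $K_z=B(z,d/5)$. Define a measure on $\partial V$ by
$$H_z(v)=\phi_V^0(v\leftrightarrow K_z).$$

**Lemma 10.** *The following hold uniformly in $V$ and $z$.*

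(a) *$c\le H_z(\partial V)\le C$.*

(b) *$H_z(B(y,\rho))\le C(\rho/d)^a$ for all $y$ and $1\le\rho\le d$. Also, $H_z(B(z,\rho)^c)\le C(d/\rho)^a$ for $\rho\ge d$.*

(c) *$H_{z'}\ge cH_z$ whenever $z'\in V$ is adjacent to $z$.*

(d) *$\phi_V^0(v\leftrightarrow w)\ge cH_z(v)H_z(w)$ for $v,w\in\partial V$.*

*Proof.* (b) For $\rho\le d/100$, apply Lemma 5 with $r=2\rho$, taking $\mathcal E$ to be the event of a blue crossing of $B(y,d/2)\setminus B(y,8\rho)$. Then use (3) and (4). For $d/100<\rho\le d$, cover the ball by boundedly many smaller ones. If $d<100$, simply count the junctions.

For the second bound, cover the shell $\{\rho<|v-z|\le2\rho\}$ by boundedly many balls of radius $\rho/20$ centred in it. Apply Lemma 5 to each with $r=\rho/10$, taking $\mathcal E$ to be the event of a blue crossing of $B(z,\rho/2)\setminus K_z$. Then sum over dyadic shells. In both arguments, scales $r<r_0$ are handled by counting junctions.

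(a) The upper bound follows from (b) with $\rho=d$. The lower bound follows from Lemmas 6 and 7 when $d$ is large, and from finite energy otherwise.

(c) and (d) For large $d$, (RSW) gives, with probability at least $c$, a blue circuit in $B(z,d/2)$ that surrounds $K_z$ and is joined in blue to $K_{z'}$. Every path from $\partial V$ to $K_z$ meets this circuit. Both claims now follow from FKG. For bounded $d$, use instead the event that $K_z\cup K_{z'}$ is entirely blue. (In (d), take $z'=z$.) ∎

*Proof of Proposition 9.* Fix $s\in[1/2,1]$ and work under $\phi_U^0$, with expectation $\mathbb E$. Let $\mathcal C$ be the set of sites joined to $K$ by an $s$-open path. Let $\overline{\mathcal C}$ be the union of $K$, $\mathcal C$ and the neighbours of $\mathcal C$ in $U$. This set is connected and contains $K$, so $V=U\setminus\overline{\mathcal C}$ is admissible.

Let $Y$ be the set of junctions of $\partial V$ adjacent to $\overline{\mathcal C}$, and let $X=\partial V\setminus Y\subset\partial U$. A *contact* is a site of $\overline{\mathcal C}$ adjacent to $U^c$. Define
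$$T=\#\{\text{contacts}\},\qquad J=\sum_{v\in X,\,w\in Y}\phi_V^0(v\leftrightarrow w).$$

**Step 1: pivotal sites.** Suppose $v\in X$ is joined in blue to $w\in Y$ within $V$. Any site of $\overline{\mathcal C}$ adjacent to $w$ is then closed and pivotal for $\{v\leftrightarrow_sK\}$. Given $V$, the law inside $V$ dominates $\phi_V^0$. Hence (2) gives
$$-\frac d{ds}\Phi_s(U)\ge c\,\mathbb EJ.\tag{5}$$
Making a contact blue connects an adjacent junction of $\partial U$ to $K$. By finite energy,
$$\mathbb ET\le C\,\Phi_s(U).\tag{6}$$

**Step 2: the cluster approaches the boundary at every scale.** For each dyadic $r\in[r_0,m]$, fix a maximal $(r/2)$-separated subset $\mathcal N_r$ of $\partial U$. Let
$$M_r=\#\{y\in\mathcal N_r:\operatorname{dist}(y,\mathcal C)\le5r\}.$$
Let $\mathcal E_y$ be the event that a blue path outside $B(y,4r)$ joins $K$ to a site at distance $4r+1$ from $y$. If $v\in B(y,r/2)$ and $v\leftrightarrow K$, then $\mathcal E_y$ occurs and $v\leftrightarrow B(y,4r)^c$. By Lemma 5 and (4),
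$$c\le\Phi_1(U)\le C\sum_{y\in\mathcal N_r}\phi_U^0(\mathcal E_y)\le C\,\mathbb EM_r.\tag{7}$$

Steps 3–5 prove the deterministic inequality
$$\sum_rM_r\le C(J+T).\tag{8}$$

**Step 3: balanced sites.** Call $z\in V$ *balanced* if $H_z(X)\ge\delta$ and $H_z(Y)\ge\delta$, where $\delta$ is a small constant. We claim that every path $z_0,\dots,z_k$ in $V$ from $X$ to $Y$ contains a balanced site.

By finite energy and Lemma 10(a), there is a constant $c_0>0$ such that
$$H_{z_0}(X)\ge c_0,\qquad H_{z_k}(Y)\ge c_0,\qquad H_{z_i}(X)+H_{z_i}(Y)\ge2c_0\ \text{ for all }i.$$
Take the first $i$ with $H_{z_i}(Y)\ge c_0$. Either $i=0$ or $H_{z_{i-1}}(X)\ge c_0$. By Lemma 10(c), $z_i$ is balanced if $\delta$ is small enough.

Call a site *special* if it is balanced or is a contact. Let $y$ be counted by $M_r$, and let $\rho\in[6r,7r]$ be an integer. The sphere of radius $\rho$ about $y$ is a circuit. It meets both $\overline{\mathcal C}$ and $U^c$, because both sets are connected and have points inside and outside it. So it contains an arc from $U^c$ to $\overline{\mathcal C}$ whose intermediate sites lie in $V$.

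If there are no intermediate sites, the arc ends at a contact. If the first junction along the arc is adjacent to $\overline{\mathcal C}$, that junction is adjacent to a contact. Otherwise the intermediate sites form a path from $X$ to $Y$. In all cases, there is a special site within distance one of the sphere.

**Step 4: counting special sites.** The function $\ell=\max(d_V,1)$ is 1-Lipschitz. Choose a maximal set $\mathcal W$ of special sites such that
$$|z-z'|>\tfrac12\max(\ell(z),\ell(z'))\quad\text{for all distinct }z,z'\in\mathcal W.$$
By maximality, for each special $z$ there is $z'\in\mathcal W$ with $\ell(z')\le2\ell(z)$ and $|z-z'|\le\min(\ell(z),\ell(z'))$.

The special sites found in Step 3 have $\ell\le9r$. Consider the points $z'\in\mathcal W\cap B(y,20r)$ with $\ell(z')\le18r$. The balls $B(z',\ell(z')+1)$ together meet all the spheres of Step 3, so the sum of their radii is at least $cr$. Each $z'$ lies within distance $20r$ of boundedly many $y\in\mathcal N_r$. Hence
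$$rM_r\le C\sum_{z\in\mathcal W:\ \ell(z)\le18r}\ell(z).$$
Dividing by $r$ and summing over dyadic $r$ gives $\sum_rM_r\le C|\mathcal W|$.

**Step 5: each balanced site contributes to $J$.** For balanced $z\in\mathcal W$, let $P_z$ be the set of pairs $(v,w)\in X\times Y$ such that
$$v,w\in B(z,L\ell(z))\qquad\text{and}\qquad|v-w|+1\ge\ell(z)/L.$$
By Lemma 10(a) and (b), we can fix the constant $L$ so that $(H_z\otimes H_z)(P_z)\ge\delta^2/2$. By Lemma 10(d), the pairs in $P_z$ contribute at least $c$ to $J$.

A given pair $(v,w)$ belongs to boundedly many sets $P_z$. Indeed, $\ell(z)$ must be comparable to $|v-w|+1$, the point $z$ must lie within distance $L\ell(z)$ of $v$, and $\mathcal W$ is separated at scale $\ell$. So $\mathcal W$ contains at most $CJ$ balanced sites, and at most $T$ contacts. This proves (8).

**Conclusion.** By (7) and (8), $\mathbb EJ+\mathbb ET\ge c\log m$. By (5) and (6),
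$$-\frac d{ds}\Phi_s(U)\ge c\log m-C\,\Phi_{1/2}(U)\qquad\text{for }s\in[1/2,1].$$
Integrating gives $\Phi_{1/2}(U)\ge c\log m-C\Phi_{1/2}(U)$. This proves Proposition 9, and with it Theorem 1. ∎

## 7. Proof of Theorem 2

Let $n=2\cosh\theta$ with $\theta>0$, let $nx^2\le1$, and assume (A2). Write $\mu=\mu^+=\mu^-$. Distances are now Euclidean.

### 7.1 A reflection positive height function

Give the loops independent signs, equal to $\pm1$ with probabilities $e^{\pm\theta}/n$. Let $h$ change by the sign of a loop when one enters that loop. This defines $h$ up to an additive constant, and the law of its gradient has all the lattice symmetries. Extend $h$ to the plane as a constant on each hexagon.

In a finite ball with zero boundary values, the weight of $h$ is a product over the triangles of $\mathbb T$. A triangle has weight:

- $1$ if $h$ is constant on it;
- $xe^{\theta/6}$ if one corner is higher than the other two;
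- $xe^{-\theta/6}$ if one corner is lower than the other two.

This holds because every loop has six more convex corners than concave ones.

Let $\vartheta$ be the reflection in a horizontal lattice line through the centre of the ball. Given the heights on that line, the two halves are independent and have mirror-image laws. Since $\mathbb P$ has no infinite paths, the law of the gradient converges locally as the ball grows. Thus, for every horizontal lattice line and all local gradient observables $F$ above it and $F'$ below it,
$$\mathbb E[F\,\vartheta F]\ge0,\qquad\mathbb E[FF']^2\le\mathbb E[F\,\vartheta F]\;\mathbb E[F'\,\vartheta F'].\tag{9}$$

### 7.2 A priori estimates

By Theorem A(3), each dyadic annulus contains a circuit of a prescribed sign with conditional probability at least $c$. This has two standard consequences.

**Arms.** A plus path joins $\Lambda_r$ to $\Lambda_R^c$ with $\mu$-probability at most $C(r/R)^a$.

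**Mixing.** Any two boundary conditions outside $\Lambda_R$ give laws on $\Lambda_r$ at total variation distance at most $C(r/R)^a$. To see this, couple either measure monotonically with the plus measure, exploring inwards until the lower configuration has a plus circuit. Inside that circuit the two laws agree.

For a finite set $W$ of faces, possibly empty, let $\mu^W$ be $\mu$ conditioned to be minus on $W$. Since $\mu^W\le\mu$, the arm bound also holds for $\mu^W$.

Let $N_j(u)$ be the number of loops around $u$ with diameter in $[2^j,2^{j+1})$. We claim that $N_j(u)$ has a geometric tail under $\mu^W$, uniformly in $j$, $u$ and $W$.

Indeed, reveal these loops from the outside in. Their inner sides alternate in sign. Given a loop with minus inner side, and given its exterior, the law inside is dominated by $\mu$. A further loop requires a plus path of diameter at least $2^j-2$ within distance $2^{j+2}$ of $u$. By box crossing and FKG (or finite energy for bounded $j$), this has probability at most $1-c$.

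In particular, $\nu_j:=\mathbb EN_j(0)\le C$. By (A2), any five consecutive $\nu_j$ have sum at least $c$.

For a bounded, compactly supported $g$ with $\int g=0$, define
$$h_R(g)=\int h(Rz)g(z)\,dz.$$
We claim that, for $g$ supported in a fixed disc and all $R\ge1$,
$$\mathbb E[h_R(g)^2]\le C\|g\|_\infty^2.\tag{10}$$

Split $h_R(g)$ into the contributions of the scales $j$. Each has mean zero, by translation invariance and $\int g=0$.

For $2^j\le R$, mixing and the tail bound show that the scale-$j$ heights at $u$ and $v$ have covariance at most $C\min(1,2^j/|u-v|)^a$ in absolute value. So this contribution has $L^2$ norm at most $C\|g\|_\infty(2^j/R)^a$, with a smaller $a$.

For $2^j>R$, the contribution vanishes unless a loop of scale $j$ meets a disc of radius $CR$. The arm and tail bounds give an $L^2$ norm of at most $C\|g\|_\infty(R/2^j)^a$. Summing over $j$ proves (10).

### 7.3 The Laplacian of the height is null

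**Lemma 11.** *Let $f\in C_c^\infty(\mathbb R^2)$ be real and supported strictly above a horizontal line, and let $\vartheta$ be the reflection in that line. Then*
$$\liminf_{R\to\infty}\mathbb E\big[h_R(\Delta f)\,h_R(\vartheta\Delta f)\big]\le0.$$

*Proof.* By (10) and a diagonal argument, there is a sequence $T\to\infty$ along which
$$q(f,f')=\lim\frac1{\log T}\int_1^T\mathbb E[h_R(\Delta f)h_R(\Delta f')]\,\frac{dR}R$$
exists for all test functions. It suffices to show that $q(f,\vartheta f)=0$.

The form $q$ is continuous and positive semidefinite. It is invariant under rotation by $\pi/3$ and under reflection in the real axis. The averaging makes it invariant under dilations $f\mapsto f(\cdot/t)$. Lattice translations and (10) make it invariant under all translations. We may therefore take the line to be the real axis. By (9), $q(f,\vartheta f)\ge0$ for all $f$ supported above it.

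By the Bochner–Schwartz theorem, the Hermitian extension of $q$ is
$$q(f,f')=\int\hat f\,\overline{\hat f'}\,dS$$
for a tempered measure $S$. Write the Fourier variable as $(k,p)=r(\cos\varphi,\sin\varphi)$. Dilation invariance gives $dS=r^3\,dr\,\sigma(d\varphi)$, with $\sigma$ a finite measure. Invariance under rotation by $\pi/3$ gives
$$\int\cos(4\varphi)\,\sigma(d\varphi)=0.\tag{11}$$

Let $\mathcal H\subset L^2(S)$ be the closure of the Fourier transforms of test functions supported in the upper half-plane. The bounded Hermitian form
$$\langle F,F'\rangle=\int F(k,p)\,\overline{F'(k,-p)}\,dS$$
is nonnegative on $\mathcal H$.

Let $b\in C_c^\infty(\mathbb R\setminus\{0\})$ be real, even and nonzero. Set
$$F_0(k,p)=b(k)\,(|k|+ip)^{-2}.$$
This function lies in $L^2(S)$. In the variable $p$, it is the transform of $b(k)\,ye^{-|k|y}\mathbf 1_{y>0}$. Convolving in $y$ with a smooth approximate identity supported in $(0,\infty)$ gives Schwartz functions supported in the upper half-plane. By dominated convergence, $F_0\in\mathcal H$.

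Put $\kappa=\int_0^\infty b(r)^2\,dr/r>0$. Since $\operatorname{Re}(|k|+ip)^{-4}=r^{-4}\cos4\varphi$, equation (11) gives
$$0\le\langle F_0,F_0\rangle=\kappa\int_{\cos\varphi\ne0}\cos(4\varphi)\,\sigma(d\varphi)=-\kappa\,\sigma(\{\pm\pi/2\}).$$
Hence $S(\{k=0\})=0$ and $\langle F_0,F_0\rangle=0$. By Cauchy–Schwarz, $\langle F_0,F'\rangle=0$ for every $F'\in\mathcal H$.

Now take
$$F'(k,p)=b(k)\,(|k|+ip)^2\,\hat f(k,p)\,\overline{\hat f(k,-p)}.$$
The last two factors are transforms of test functions supported in the upper half-plane. Their product is the transform of a convolution, which is also supported there. The first two factors preserve this property. So $F'$ is a Schwartz function in $\mathcal H$, and
$$0=\langle F_0,F'\rangle=\int b(k)^2\,\hat f(k,p)\,\overline{\hat f(k,-p)}\,dS.$$
Letting $b^2$ increase to $\mathbf 1_{k\ne0}$ gives $q(f,\vartheta f)=0$. ∎

### 7.4 A flat wall

Let $W$ be the set of faces on the real axis between $-2R$ and $2R$. Let $\mathcal X$ be the event that $h$, or equivalently the spin, is constant on $W$. Given $\mathcal X$, the loops are the interfaces of $\mu^W$. Their signs remain independent, with mean $\tanh\theta$.

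Fix a small $\rho>0$, and write $z=(z_1,z_2)$. We choose four smooth functions:

- a probability density $\chi$ supported in $(-1,1)$;
- a probability density $\eta$ supported in $(\rho,2\rho)$;
- the solution $\psi$ of $\psi''=\eta$ that vanishes on $(-\infty,\rho]$;
- a cutoff $\zeta$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.

The functions $\chi$ and $\zeta$ do not depend on $\rho$. Put $f(z)=\chi(z_1)\psi(z_2)\zeta(z_2)$. Then
$$\Delta f=\chi(z_1)\eta(z_2)+g,\tag{12}$$
where $g$ is supported in $[-1,1]\times[\rho,1]$ and is bounded uniformly in $\rho$.

**First estimate.** Let $\vartheta_R$ be the reflection in a horizontal lattice line nearest to height $\rho R/2$. We claim that
$$\mathbb P(\mathcal X\cap\vartheta_R\mathcal X)\le C(\rho)\,\mathbb P(\mathcal X)^2.$$

If the two walls have opposite signs, use FKG. Suppose instead that both are minus, the plus case being symmetric. By box crossing, with conditional probability at least $c(\rho)$, a fixed annular region separating the walls contains a plus circuit around $W$. On the other hand, under $\mu$, given the outermost such circuit and its exterior, the probability that $W$ is minus is at most its unconditional value. The claim follows.

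By (9),
$$\mathbb E[h_R(\Delta f)\mid\mathcal X]^2\le C(\rho)\,\mathbb E\big[h_R(\Delta f)\,\vartheta_Rh_R(\Delta f)\big].$$
By (10), moving the mirror to height exactly $\rho R/2$ changes the right side by $o(1)$. Lemma 11 therefore gives, for every fixed $\rho$,
$$\liminf_{R\to\infty}\big|\mathbb E[h_R(\Delta f)\mid\mathcal X]\big|=0.\tag{13}$$

**Second estimate.** Average over the signs of the loops. Since $\int\Delta f=0$,
$$\mathbb E[h_R(\Delta f)\mid\mathcal X]=\tanh\theta\sum_j\int\big(\mathbb E[N_j(Rz)\mid\mathcal X]-\nu_j\big)\Delta f(z)\,dz.\tag{14}$$
Take $R$ large and $z\in[-1,1]\times[\rho,1]$. We distinguish three ranges of scales. The constants below do not depend on $\rho$.

- If $2^j\le Rz_2$, mixing and the tail bound give $|\mathbb E[N_j(Rz)\mid\mathcal X]-\nu_j|\le C(2^j/(Rz_2))^a$.
- If $Rz_2<2^j\le R$, a loop of scale $j$ can neither cross nor surround $W$. If it surrounds $Rz$, it must pass between $Rz$ and $W$. The arm and tail bounds give $\mathbb E[N_j(Rz)\mid\mathcal X]\le C(Rz_2/2^j)^a$.
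- If $2^j>R$, the integral $\int N_j(Rz)\Delta f(z)\,dz$ vanishes unless a loop of scale $j$ meets the disc of radius $2R$. The $j$-th term of (14) is therefore at most $C(R/2^j)^a$ in absolute value.

All three bounds have bounded sums over $j$, and $\|\Delta f\|_1\le C$. So the sum in (14) equals
$$-\int\Big(\sum_{Rz_2<2^j\le R}\nu_j\Big)\Delta f(z)\,dz+O(1).$$
The inner sum lies between $c\log(1/z_2)-C$ and $C\log(1/z_2)+C$. Since $\log(1/z_2)$ is integrable, the term $g$ in (12) contributes $O(1)$. The term $\chi\eta$ contributes at most $C-c\log(1/\rho)$. Thus, for all large $R$,
$$\mathbb E[h_R(\Delta f)\mid\mathcal X]\le\tanh\theta\,\big(C-c\log(1/\rho)\big).$$
Since $\theta>0$, this contradicts (13) when $\rho$ is small. Hence (A2) fails, and Theorem 2 follows from Theorem A. ∎

## References

[BKW] R. Baxter, S. Kelland, F. Wu, Equivalence of the Potts model or Whitney polynomial with an ice-type model, *J. Phys. A* 9 (1976).

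[DC] H. Duminil-Copin, Divergence of the correlation length for critical planar FK percolation with 1 ≤ q ≤ 4 via parafermionic observables, arXiv:1208.3787.

[DGPS] H. Duminil-Copin, A. Glazman, R. Peled, Y. Spinka, Macroscopic loops in the loop O(n) model at Nienhuis' critical point, *J. Eur. Math. Soc.* 23 (2021), 315–347.

[DKLM] H. Duminil-Copin, K. Kozlowski, P. Lammers, I. Manolescu, Gaussian free field convergence of the six-vertex model with −1 ≤ Δ ≤ −1/2, arXiv:2603.06268.

[DMNS] E. Domany, D. Mukamel, B. Nienhuis, A. Schwimmer, Duality relations and equivalences for models with O(N) and cubic symmetry, *Nucl. Phys. B* 190 (1981).

[DPSS] H. Duminil-Copin, R. Peled, W. Samotij, Y. Spinka, Exponential decay of loop lengths in the loop O(n) model with large n, arXiv:1412.8326.

[DS] H. Duminil-Copin, S. Smirnov, The connective constant of the honeycomb lattice equals √(2+√2), *Ann. of Math.* 175 (2012).

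[DT] H. Duminil-Copin, V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, *Comm. Math. Phys.* 343 (2016).

[F] C. Fan, On critical properties of the Ashkin–Teller model, *Phys. Lett. A* 39 (1972).

[GHZ] A. Glazman, M. Harel, N. Zelesko, Planar percolation and the loop O(n) model, arXiv:2508.20917.

[GL] A. Glazman, P. Lammers, Delocalisation and continuity in 2D: loop O(2), six-vertex, and random-cluster models, arXiv:2306.01527.

[GM1] A. Glazman, I. Manolescu, Uniform Lipschitz functions on the triangular lattice have logarithmic variations, *Comm. Math. Phys.* 381 (2021).

[GM2] A. Glazman, I. Manolescu, Exponential decay in the loop O(n) model: n > 1, x < 1/√3 + ε(n), arXiv:1810.11302.

[L] M. Lis, Spins, percolation and height functions, *Electron. J. Probab.* 27 (2022).

[N] B. Nienhuis, Exact critical point and critical exponents of O(n) models in two dimensions, *Phys. Rev. Lett.* 49 (1982).

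[O1] OpenAI, Gaussian free-field limits of weighted integer Lipschitz heights, preprint (2026), github.com/openai/math.

[O2] OpenAI, The Gaussian free field limit of integer Lipschitz heights with two-arc boundary data, preprint (2026), github.com/openai/math.

[RS] G. Ray, Y. Spinka, A short proof of the discontinuity of phase transition in the planar random-cluster model with q > 4, *Comm. Math. Phys.* 378 (2020).

[T] L. Taggi, Shifted critical threshold in the loop O(n) model at arbitrary small n, arXiv:1806.09360.
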